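\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{{\mathbf P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ovX}{{\overline X}}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[The Hasse principle for rational surfaces of index one]{The Hasse principle for rational surfaces of index one over function fields in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the function field of any complex surface, there is a smooth projective geometrically rational surface which has a point in every completion and a zero-cycle of degree one, but no rational point. It becomes rational over a quadratic extension and over a cubic extension. Thus no obstruction coming from zero-cycles or from unramified cohomology accounts for this failure of the Hasse principle.
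\end{abstract}

\maketitle

\section{Introduction}

We begin by collecting some standard implications. Unless they are residue fields of valuations, all fields have characteristic zero.

\begin{theo}\label{known}
Let $X$ be a smooth, projective, geometrically integral variety over a field $K$. Consider the following properties.

(i) There are finite extensions $K_1,\dots,K_r$ of $K$, whose degrees have greatest common divisor $1$, such that $X_{K_i}$ is $K_i$-rational for each $i$.

(ii) The variety $X$ is universally $CH_0$-trivial: for every field $F\supset K$, the degree map $CH_0(X_F)\to\Z$ is bijective.

(iii) For every field $F\supset K$ and all $m,n,j$, the map
$$H^n(F,\mu_m^{\otimes j})\to H^n_{nr}(F(X)/F,\mu_m^{\otimes j})$$
is bijective.

(iv) The variety $X$ has index one, that is, it carries a zero-cycle of degree $1$.

Property (i) implies (ii), and (ii) implies both (iii) and (iv).
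\end{theo}

\begin{proof}
The group $CH_0$ is a birational invariant of smooth projective varieties. Under (i), the degree map is therefore bijective over each factor of $F\otimes_KK_i$. By restriction and corestriction, its kernel and cokernel over $F$ are killed by every $[K_i:K]$, so they vanish. That (ii) implies (iii) is contained in \cite[Thm.~2.11]{Me}. The last implication is clear.
\end{proof}

Over a number field, Colliot-Th\'el\`ene and Sansuc \cite{CTS80} conjectured that the Brauer--Manin obstruction is the only obstruction to the Hasse principle for geometrically rational surfaces. In particular, such a surface should have a rational point as soon as it has index one and is everywhere locally soluble.

Now let $K$ be the function field of a surface over an algebraically closed field $k$. The arithmetic of homogeneous spaces over $K$ closely resembles that over a totally imaginary number field \cite{CGP,dJHS}. Moreover, the reciprocity laws on two-dimensional schemes attach to unramified cohomology classes an obstruction of Brauer--Manin type, introduced by Colliot-Th\'el\`ene, Parimala and Suresh \cite{CPS}. This raises the question whether a geometrically rational $K$-surface of index one which is everywhere locally soluble has a rational point. The answer is negative, even if one assumes the strongest of the four properties above.

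By a \emph{place} of $K/k$ we mean a nontrivial valuation $v$ of $K$, of any rank, which is trivial on $k$. We write $K_v$ for the henselization.

\begin{theo}\label{main}
Let $k$ be an algebraically closed field of characteristic zero and $K$ the function field of a surface over $k$. There is a smooth projective $K$-surface $X$, fibred in conics over $\PP^1_K$ with six degenerate geometric fibres, with the following properties.

(a) It becomes rational over a quadratic extension and over a cubic extension of $K$, and the Galois module $\Pic(\ovX)$ is stably permutation.

(b) One has $X(K_v)\neq\emptyset$ for every place $v$ of $K/k$.

(c) There is a smooth projective model $S$ of $K/k$ such that, for every closed point $M\in S$, the surface $X$ is rational over the fraction field of the henselian local ring $\mathcal O^h_{S,M}$.

(d) One has $X(K)=\emptyset$.
\end{theo}

For $K=\C(s,t)$, one may take a smooth projective model of
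$$y^2-(s^2-4)z^2=t\,P(x)\,P(gx),\qquad P(x)=x^3-3x-s,\quad g=\frac{t(1+5t)}{t+5}.$$
The proof is elementary. It is completed in \S\ref{concl} (Theorem \ref{mainbis}), using the birational properties established in \S\ref{cubics} and the study of points over valued fields in \S\ref{valued}. Although the statement concerns only complex varieties, the absence of rational points is detected by reduction modulo $5$.

Let us compare this with earlier examples. Colliot-Th\'el\`ene and Coray \cite{CTC} gave conic bundles of index one without rational points over $p$-adic fields. Parimala \cite{Pa} gave projective homogeneous varieties with the same properties over Laurent series fields over $p$-adic fields. In both cases the ground field is complete. Failures of the Hasse principle over two-dimensional fields are known for torsors \cite{CPS} and for quadrics \cite{AS}; a quadric without points has index two, by Springer's theorem.

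Two ideas in our proof come from the literature. The use of a cubic polynomial whose discriminant splits the conics is due to Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS}. Ruling out rational sections by degenerating a family is a method used by Graber, Harris, Mazur and Starr \cite{GHMS}.

Theorems \ref{known} and \ref{main} together give the following.

\begin{cor}
Let $K$ be as in Theorem \ref{main}.

(i) The Hasse principle with respect to the places of $K/k$ fails for geometrically rational $K$-surfaces of index one. It fails even for surfaces all of whose unramified cohomology classes, in every degree and over every extension of $K$, are constant.

(ii) A geometrically rational $K$-surface may be everywhere locally soluble, be universally $CH_0$-trivial and have a stably permutation Picard module, without being stably rational, retract rational or unirational.
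\end{cor}

\begin{proof}
The surface of Theorem \ref{main} has property (i) of Theorem \ref{known}, hence all four properties. Each of the three rationality conditions in (ii) would give it a $K$-point.
\end{proof}

\section{Two cubics with the same discriminant}\label{cubics}

Let $F$ be a field and $a\in F^*$. Let $P_1,P_2\in F[x]$ be coprime separable polynomials of degree $3$, not necessarily monic, \emph{whose discriminants belong to $aF^{*2}$}. Put $R=P_1P_2$. Let $X\to\PP^1_F$ be the smooth projective conic bundle obtained by gluing the two families of plane conics
$$y^2-az^2=R(x)w^2,\qquad y^2-az^2=x'^6R(1/x')w'^2$$
by means of $x'=1/x$ and $w'=x^3w$. Its degenerate geometric fibres lie over the six roots of $R$. Its fibre at infinity is the conic $y^2-az^2=cw'^2$, where $c$ is the leading coefficient of $R$.

\begin{prop}\label{rational}
If $a$ is a square in $F$, or if each of $P_1$ and $P_2$ has a root in $F$, then $X$ is $F$-rational.
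\end{prop}

\begin{proof}
If $a$ is a square, the generic conic has a rational point with $w=0$, and the result follows.

Suppose that $P_i=c_i(x-\theta_i)Q_i$ with $\theta_i\in F$ and $Q_i$ monic of degree $2$. Then
$$\operatorname{disc}(P_i)=c_i^4\,Q_i(\theta_i)^2\operatorname{disc}(Q_i),$$
so $\operatorname{disc}(Q_i)\in aF^{*2}$. Hence $Q_i=(x-m_i)^2-ad_i^2$ for some $m_i,d_i\in F$. The substitution
$$y+z\sqrt a=(Y+Z\sqrt a)(x-m_1+d_1\sqrt a)(x-m_2+d_2\sqrt a)$$
is defined over $F$. It shows that $X$ is birational to the smooth quadric
$$Y^2-aZ^2=c_1c_2(x-\theta_1)(x-\theta_2).$$
This quadric has the $F$-point $(x,Y,Z)=(\theta_1,0,0)$, so it is $F$-rational.
\end{proof}

\begin{prop}\label{pic}
Assume that $X$ is rational over an extension of degree $2$ and over an extension of degree $3$ of $F$. Then $\Pic(\ovX)$ is stably permutation.
\end{prop}

\begin{proof}
Let $U\subset X$ be the affine open set given by $y^2-az^2=R(x)\neq0$. Over $\overline F$, put $u_\pm=y\pm z\sqrt a$. The functions $x$ and $u_+$ identify $\overline U$ with the product of ${\mathbf G}_m$ and an open subset of the affine line. Thus $\Pic(\overline U)=0$, and we have an exact sequence of Galois lattices
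\begin{equation}\label{seq}
0\to\Lambda\to D\to\Pic(\ovX)\to0.
\end{equation}
Here $\Lambda=\overline F[U]^*/\overline F^*$, and $D$ is the permutation module of divisors supported outside $\overline U$.

The lattice $\Lambda$ is generated by $u_+$, $u_-$ and the six functions $x-\theta$ with $R(\theta)=0$. The only relation comes from $u_+u_-=R$. Hence $\Lambda=\Pi/\Z r$, where $\Pi$ is a permutation module with basis $e_+,e_-,(e_\theta)$ and
$$r=e_++e_--\sum_\theta e_\theta.$$
Define an invariant linear form on $\Pi$ by sending $e_\pm$ to $2$, and $e_\theta$ to $1$ or $0$ according as $\theta$ is a root of $P_1$ or of $P_2$. It takes the value $1$ on $r$. Therefore $\Lambda\oplus\Z\simeq\Pi$.

Over each of the two extensions in the statement, $X$ is rational, so $\Pic(\ovX)$ becomes stably permutation \cite[\S2.A]{CTS87}. Every extension of one stably permutation lattice by another splits. By restriction and corestriction, the class of \eqref{seq} is thus killed by $2$ and by $3$, and so it is zero. We conclude that $\Pic(\ovX)\oplus\Pi\simeq D\oplus\Z$.
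\end{proof}

\section{Points over valued fields}\label{valued}

Let $k$ be algebraically closed and let $\varepsilon\in k^*$. Over $k(s,t)$ we put
$$a=s^2-4,\qquad P(x)=x^3-3x-s,\qquad g=\frac{t(1+\varepsilon t)}{t+\varepsilon}.$$
The discriminant of $P$ is $-27a$, and $-27$ is a square in $k$. The cubics $P_1=tP(x)$ and $P_2=P(gx)$ therefore have discriminant $a$ up to squares. They are coprime, because the roots of $P$ are nonzero and algebraic over $k(s)$, whereas $g$ is transcendental over $k(s)$.

Let $X_\varepsilon$ be the surface attached to these data in \S\ref{cubics}. It has the affine equation
\begin{equation}\label{Xeps}
y^2-az^2=t\,P(x)\,P(gx).
\end{equation}
Its fibres at $x=0$ and $x=\infty$ are isomorphic to the conics
$$C_0:\ y^2-az^2=t\,w^2,\qquad C_\infty:\ y^2-az^2=tg\,w^2.$$

\begin{lem}\label{twolines}
Let $L$ be a field containing $k(s,t)$.

(i) If $a$ is a square in $L$, or if $P$ has a root in $L$, then $X_\varepsilon$ is rational over $L$.

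(ii) If $L$ contains the henselization of $k(s)$ at a place of $k(s)/k$, then $X_\varepsilon$ is rational over $L$.

(iii) If $L$ contains the henselization of $k(t)$ at a place of $k(t)/k$, then $X_\varepsilon(L)\neq\emptyset$.
\end{lem}

\begin{proof}
A root $\theta$ of $P$ gives the roots $\theta$ of $P_1$ and $\theta/g$ of $P_2$. So (i) follows from Proposition \ref{rational}.

The henselization in (ii) has a procyclic absolute Galois group. The Galois group of $P$ over it is thus a cyclic subgroup of $\mathfrak S_3$. If this subgroup has order $1$ or $2$, then $P$ has a root. If it has order $3$, then $a$ is a square. In either case (i) applies.

For (iii), note that $t$ has odd valuation only at $0$ and $\infty$. The function $tg=t^2(1+\varepsilon t)/(t+\varepsilon)$ has even valuation at these two places. At every place, one of $t$ and $tg$ therefore has even valuation, and is then a square in the henselization. So one of the conics $C_0$ and $C_\infty$ has an $L$-point.
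\end{proof}

\begin{prop}\label{local}
Let $K$ be a finite extension of $k(s,t)$. Then $X_\varepsilon(K_v)\neq\emptyset$ for every place $v$ of $K/k$.
\end{prop}

\begin{proof}
If $v$ is nontrivial on $k(s)$ or on $k(t)$, then $K_v$ contains the corresponding henselization, and Lemma \ref{twolines} applies.

Otherwise $a$ and $t$ are units at $v$, so $C_0$ has smooth reduction. Since $v$ is nontrivial, its residue field has transcendence degree at most $1$ over $k$. By Tsen's theorem, the reduction of $C_0$ has a rational point. This point lifts to $C_0(K_v)$ by Hensel's lemma.
\end{proof}

We turn to valuations which are nontrivial on the constants. Let $\nu$ be a real valuation of $k$ with $\nu(\varepsilon)>0$, whose residue field $\kappa$ has characteristic different from $2$. Extend it to $k(s,t)$ by the Gauss rule
$$\nu\Big(\sum c_{ij}s^it^j\Big)=\min\nu(c_{ij}).$$
The residue field of this extension is the rational function field $\kappa(s,t)$.

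\begin{prop}\label{nopoint}
Let $L$ be a valued extension of $(k(s,t),\nu)$ whose residue field is still $\kappa(s,t)$. Then $X_\varepsilon(L)=\emptyset$.
\end{prop}

\begin{proof}
We use two facts about the residue field.

First, $x^3-3x-s$ has no root in $\kappa(s,t)$. Indeed, it has degree one in $s$ with constant leading coefficient, so it is irreducible in $\kappa[s,t,x]$.

Second, the conic $y^2-(s^2-4)z^2=tw^2$ has no point over $\kappa(s,t)$. Indeed, $s^2-4$ is not a square in $\kappa(s)$. For $(y,z)\neq(0,0)$, the left-hand side is therefore nonzero and has even $t$-adic valuation. The right-hand side is zero or has odd valuation.

Let $\mathfrak m$ be the maximal ideal of the valuation ring of $L$. Since $\nu(\varepsilon)>0$, we have $g\in1+\mathfrak m$. We claim that for every $x\in L$,
\begin{equation}\label{ratio}
P(x)\neq0\qquad\text{and}\qquad P(gx)/P(x)\in1+\mathfrak m.
\end{equation}
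If $\nu(x)\geq0$, then $P(x)$ and $P(gx)$ have the same residue, which is nonzero by the first fact. If $\nu(x)<0$, then both $P(x)$ and $P(gx)$ belong to $x^3(1+\mathfrak m)$. This proves \eqref{ratio}.

It follows that the fibre of $X_\varepsilon$ over any $x\in L$ is isomorphic to a conic
$$y^2-az^2=tu\,w^2\qquad\text{with } u\in1+\mathfrak m.$$
The same is true of the fibre at infinity, with $u=g$. An $L$-point of such a conic, written in integral coordinates one of which is a unit, would reduce to a point of the conic in the second fact. Hence no fibre over $\PP^1(L)$ has an $L$-point.
\end{proof}

To treat an arbitrary function field, we choose $s$ and $t$ suitably.

\begin{lem}\label{coordinates}
Let $\nu$ be a nontrivial real valuation of $k$, and let $K$ be the function field of a surface over $k$. There is a transcendence basis $s,t$ of $K/k$ such that $K$ embeds, over $k(s,t)$, in the completion of $k(s,t)$ for the Gauss valuation.
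\end{lem}

\begin{proof}
By the primitive element theorem, $K=k(s_0,t_0,\eta_0)$, where the generators satisfy an irreducible polynomial equation $f(s_0,t_0,\eta_0)=0$ with $\partial f/\partial\eta_0\neq0$. Choose a $k$-point of the surface $f=0$ at which this derivative does not vanish, and translate it to the origin. After multiplying $f$ by a constant, we have
$$f=\eta_0+\sum c_{ijl}\,s_0^it_0^j\eta_0^l,$$
where the triples $(0,0,0)$ and $(0,0,1)$ do not occur in the sum.

For $\mu\in k^*$, substitute $s_0=\mu^2s$, $t_0=\mu^2t$ and $\eta_0=\mu\eta$. Then
$$\mu^{-1}f=\eta+\sum c_{ijl}\,\mu^{2i+2j+l-1}s^it^j\eta^l,$$
and every exponent $2i+2j+l-1$ is at least $1$. If $\nu(\mu)$ is large enough, this polynomial in $\eta$ has integral coefficients for the Gauss valuation of $k(s,t)$, and its reduction is $\eta$. By Hensel's lemma it has a root in the completion. As the polynomial is irreducible over $k(s,t)$, this root defines the required embedding.
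\end{proof}

\section{Conclusion}\label{concl}

We can now prove Theorem \ref{main}, in the following more precise form.

\begin{theo}\label{mainbis}
Let $k$ be an algebraically closed field of characteristic zero and $K$ the function field of a surface over $k$. There is a transcendence basis $s,t$ of $K/k$ for which the $K$-surface $X$ defined by \eqref{Xeps} with $\varepsilon=5$ has properties (a) to (d) of Theorem \ref{main}. If $K=k(s,t)$ is purely transcendental, the given basis $s,t$ is suitable.
\end{theo}

\begin{proof}
Extend the $5$-adic valuation of $\mathbb Q$ to a real valuation $\nu$ of $k$: use the Gauss rule on a transcendence basis, then extend to the algebraic closure. Choose $s,t$ as in Lemma \ref{coordinates}. If $K=k(s,t)$, the conclusion of that lemma already holds.

The completion of $k(s,t)$ has residue field $\kappa(s,t)$ and contains $K$. Proposition \ref{nopoint} therefore gives (d).

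By (d) and Lemma \ref{twolines} (i), the element $a$ is not a square in $K$, and $P$ has no root in $K$. So $K(\sqrt a)$ and $K[x]/(P)$ are fields, of degrees $2$ and $3$ over $K$. The same lemma shows that $X$ is rational over both. Together with Proposition \ref{pic}, this gives (a).

Property (b) is Proposition \ref{local}.

For (c), choose a smooth projective model $S$ of $K/k$ on which $s$ defines a morphism $S\to\PP^1_k$. For a closed point $M\in S$, the ring $\mathcal O^h_{S,M}$ contains the henselization of the local ring of $\PP^1_k$ at the image of $M$. We conclude by Lemma \ref{twolines} (ii).
\end{proof}

\begin{rema}
The example is minimal in two respects. By \cite{CTC}, a conic bundle over $\PP^1$ of index one with at most five degenerate geometric fibres has a rational point. So the number six cannot be lowered.

Next, the Galois group acts on $\Pic(\ovX)$ through $\mathfrak S_3$, and no example satisfying (ii) of Theorem \ref{known} exists with a cyclic group. Indeed, let $Y$ be a geometrically rational surface which is universally $CH_0$-trivial and whose Picard module is split by a cyclic extension. We may assume that $Y$ is minimal. Over $K(Y)$ it remains minimal and acquires a point. Its Picard module is a direct summand of a permutation module \cite[Appendix A]{Gi}. By the main theorem of \cite{CT}, the surface $Y$ is then rational over $K(Y)$. Hence its canonical class has self-intersection at least $5$ \cite{Is}. Such a surface has a rational point if it has index one \cite{Co,CTC}.
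\end{rema}

\begin{rema}
Our surface fails to be stably rational because it has no rational point. We do not decide whether a geometrically rational surface \emph{with} a rational point and a stably permutation Picard module is always stably rational. This is true for quartic del Pezzo surfaces, by the theorem of Tschinkel and Zhang on their universal torsors \cite{TZ}. The statement on torsors fails for some conic bundles with six degenerate fibres \cite{STZ}. The surface $X$ of Theorem \ref{mainbis}, taken over its own function field, is a test case.
\end{rema}

\end{document}
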